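\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,enumerate}

\theoremstyle{definition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{conjecture}[equation]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\fa}{\mathfrak{a}}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Aut}{Aut}

\title{On birational rigidity of weighted Fano double covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, in every dimension at least three, every quasi-smooth terminal Fano double cover of a weighted projective space of Fano index one is birationally rigid.
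\end{abstract}

\maketitle

\section{Introduction}
\label{section:intro}

The Minimal Model Program reduces the birational classification of uniruled varieties to that of Mori fibre spaces. A complex Fano variety $X$ of Picard number one with terminal $\mathbb{Q}$-factorial singularities is \emph{birationally rigid} if it is the only Mori fibre space in its birational class. It is \emph{birationally superrigid} if, in addition, $\Bir(X)=\Aut(X)$.

In this paper, a \emph{Fano hypersurface} is a well-formed quasi-smooth hypersurface
$$
X=X_d\subset\PP(a_0,\dots,a_{n+1}),\qquad a_0\leqslant\dots\leqslant a_{n+1},\qquad n\geqslant 3,
$$
that is not a linear cone, has terminal singularities, and has positive \emph{index} $\iota_X=\sum a_i-d$. In dimension three there are $130$ families of them, and $95$ have index one.

\begin{theorem}[{\cite{CPR,CP,ACP}}]
\label{theorem:threefolds}
A Fano hypersurface of dimension three is birationally rigid exactly when $\iota_X=1$.
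\end{theorem}

The birationally solid threefolds of higher index, predicted in \cite{ACP}, were then classified by Okada \cite{Okada}.

Much less is known for $n\geqslant 4$. Superrigidity of smooth hypersurfaces of index one in $\PP^{n+1}$ was completed by de Fernex \cite{dF}. For smooth double covers of $\PP^n$ of index one it is due to Iskovskikh \cite{Isk} if $n=3$, and to Pukhlikov \cite{Pukh-double} in general. Some singular weighted examples are also known, see for instance \cite{CSZ}. However, there are already $11618$ families of Fano hypersurfaces of index one and dimension four \cite{BK}. The proof of Theorem~\ref{theorem:threefolds} does not carry over to them. It goes through the singular points of each family one at a time, and it uses Kawamata's theorem \cite{Kawamata} that a terminal threefold quotient point has only one divisorial extraction. No such classification is available in higher dimension.

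We say that $X$ is a \emph{double cover} if $d=2a_{n+1}$. If also $\iota_X=1$, then $a_0+\dots+a_n=a_{n+1}+1$, so $a_n<a_{n+1}$. By quasi-smoothness, $X$ can then be given by an equation
$$
z^2=g(x_0,\dots,x_n).
$$
Double covers make up $48$ of the $95$ threefold families (cf.\ \cite{JK}). Our main result treats all double covers of index one at once, with no restriction on the dimension or on the weights, and with no generality assumption.

\begin{theorem}
\label{main-theorem}
Let $X$ be a Fano hypersurface of index one and dimension $n\geqslant 3$ that is a double cover. Then $X$ is birationally rigid. Moreover,
\begin{enumerate}[(i)]
\item if $a_{n+1}\neq 2a_n$, then $X$ is birationally superrigid;
\item if $a_{n+1}=2a_n$, then $X$ can be given by
$$
z^2=(x_n^2+h_2)^2+h_3x_n+h_4,\qquad h_i\in\CC[x_0,\dots,x_{n-1}].
$$
It is birationally superrigid if $h_3=0$. Otherwise, $\Bir(X)$ is generated by $\Aut(X)$ and an infinite dihedral group that meets $\Aut(X)$ trivially.
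\end{enumerate}
\end{theorem}

\begin{corollary}
Such a double cover is irrational, and it is not birational to a Mori fibration over a base of positive dimension. Two such double covers are birational only if they are isomorphic.
\end{corollary}

For example, every quasi-smooth fourfold $X_{3486}\subset\PP(1,41,42,498,1162,1743)$ is birationally superrigid. For each $r\geqslant 2$, a general $X_{4r}\subset\PP(1^{r+1},r,2r)$ is birationally rigid and has infinitely many birational automorphisms. For $n=3$ the rigidity statement is contained in \cite{CP}, and only the proof, which uses no list of families, is new.

The first step of the proof applies to all hypersurfaces.

\begin{theorem}
\label{theorem:points}
Let $X$ be a Fano hypersurface of index one, and let $D\in|-mK_X|$. Then every exceptional divisor over $X$ with negative discrepancy for $(X,\frac1mD)$ has a point as its centre.
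\end{theorem}

These results support the following expectation.

\begin{conjecture}
\label{conjecture:main}
Every Fano hypersurface of index one is birationally rigid.
\end{conjecture}

In Section~\ref{section:points} we attach to each divisor over $X$ a degeneration of $X$ that depends only on the fractional part of its discrepancy. This replaces Kawamata's theorem and gives Theorem~\ref{theorem:points}. In Section~\ref{section:large} we exclude divisors of discrepancy at least one over double covers. In Section~\ref{section:small} we treat the remaining divisors and prove Theorem~\ref{main-theorem}. We do not prove Conjecture~\ref{conjecture:main}. Section~\ref{section:evidence} records what the method gives for other hypersurfaces, and what is missing.

\section{Maximal centres are points}
\label{section:points}

Let $X=\{f=0\}$ be a Fano hypersurface of index one. Let $V\subset\A^{n+2}$ be its affine cone, and let $R=\bigoplus R_m$ be the coordinate ring of $V$. Since $V$ has an isolated hypersurface singularity and $\dim V\geqslant 4$, the ring $R$ is factorial \cite[XI, 3.14]{SGA2}. The class group of $X$ is generated by $-K_X$, and $R_m=H^0(X,-mK_X)$. For basic facts on pairs, including inversion of adjunction, we refer to \cite{Kollar}.

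Fix an exceptional prime divisor $E$ over $X$, with discrepancy $a_E>0$. Let $Z\subset V$ be the cone over its centre. For $0\neq s\in R_m$ put $v(s)=\ord_E(\Div s)\in\mathbb{Q}$. We call $E$ \emph{maximal} if there are $m>0$ and coprime $s_1,s_2\in R_m$ such that
\begin{equation}
\label{eq:maximal}
v(s_1)>a_Em\qquad\text{and}\qquad v(s_2)>a_Em.
\end{equation}

Let $\theta=\{a_E\}$ be the fractional part of $a_E$. Since $\Div s\sim-mK_X$, we have $v(s)-a_Em\in\ZZ$. Hence
$$
w(s)=v(s)-\theta m
$$
is an integer. Taking the minimum over homogeneous components extends $v$ and $w$ to valuations on $R$. The centre of $v$ on $V$ is $Z$.

Let $\omega$ be the residue form on $V$, which has degree $\iota_X=1$. Let $\tau$ be a homogeneous rational function of degree one on $V$. Then $\omega=\tau\,\omega'\wedge d\tau/\tau$, where $\omega'$ is a rational form on $X$ with divisor $-\Div\tau$. Thus $\ord_E\omega'=a_E-v(\tau)$. The valuation $v$ is monomial in $\tau$ and a local equation of $E$, so its log discrepancy is
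\begin{equation}
\label{eq:logdisc}
A_V(v)=v(\tau)+\ord_E\omega'+1=a_E+1.
\end{equation}

Suppose that $\theta\neq0$. Put
$$
q_i=\lfloor\theta a_i\rfloor,\qquad \alpha_i=\{\theta a_i\},\qquad c=\lfloor\theta d\rfloor,\qquad \varepsilon=c-1-\sum q_i,\qquad \delta=\lfloor a_E\rfloor-\varepsilon.
$$
Let $\Lambda\subset\A^{n+2}$ be the subspace on which all $x_i$ with $\alpha_i\neq0$ vanish. We have $v(x_i)\in\alpha_i+\ZZ_{\geqslant0}$, so that $Z\subset\Lambda$.

The \emph{$q$-degree} of a polynomial is its degree for the weights $q_i$. A monomial $\prod x_i^{m_i}$ of degree $d$ and $q$-degree $c-j$ satisfies
\begin{equation}
\label{eq:monomial}
\sum\alpha_im_i=\{\theta d\}+j,
\end{equation}
so $j\geqslant0$. Write $f=f_0+f_1+\cdots$, where $f_j$ collects the terms of $q$-degree $c-j$. Define
$$
W=\big\{f_0(\bar x)+uf_1(\bar x)+u^2f_2(\bar x)+\dots=0\big\}\subset\A^{n+3},\qquad W_0=W\cap\{u=0\}.
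$$
We identify $\{u=0\}$ with $\A^{n+2}$, so that $W_0=\{f_0=0\}$.

By \eqref{eq:monomial}, each $f_j$ with $j\geqslant1$ vanishes to order at least two along $\Lambda$. Therefore
\begin{equation}
\label{eq:smooth}
f_0(P)=0\quad\text{and}\quad df_0(P)=df(P)\neq0\qquad\text{for all }0\neq P\in V\cap\Lambda.
\end{equation}
So $W$ and $W_0$ are smooth at these points. In particular, $f_0\neq0$. Hence $\CC[W]$ is the subring of $R[u^{\pm1}]$ generated by $u$ and the elements $\bar x_i=u^{q_i}x_i$.

Extend $w$ to $R[u^{\pm1}]$ by $w(\sum s_ku^k)=\min(w(s_k)+k)$. Then $w(\bar x_i)=v(x_i)-\alpha_i\geqslant0$. So $w$ is a divisorial valuation with a centre $C\subset W_0$.

\begin{lemma}
\label{lemma:degeneration}
If $\theta\neq0$, then $Z\subset C$ and
\begin{equation}
\label{eq:age}
\sum\alpha_i-\{\theta d\}=1+\theta+\varepsilon.
\end{equation}
Moreover, $A_W(w)=1+\delta$, and both $\varepsilon$ and $\delta$ are non-negative.
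\end{lemma}

\begin{proof}
The centre $C$ is invariant under the two-dimensional torus that acts on $R[u^{\pm1}]$. This torus contains a one-parameter subgroup whose weights on the $\bar x_i$ are proportional to the $\alpha_i$. So $C$ contains its own projection to $\Lambda$. For a homogeneous polynomial $\varphi$ on $\Lambda$ we have $w(\varphi(\bar x))=v(\varphi(x))$. Hence the closure of this projection is $Z$.

Equality \eqref{eq:age} follows from $\sum a_i=d+1$. Its left hand side is the age of $\exp(2\pi\sqrt{-1}\theta)$ acting on $T_PV$, for $0\neq P\in Z$. It exceeds $1$ by the Reid--Tai criterion \cite{Reid}, so $\varepsilon\geqslant0$.

The residue form on $W$ is $\pm u^{-\varepsilon}\omega\wedge du/u$. As in \eqref{eq:logdisc}, we get
$$
A_W(w)=-\varepsilon+w(\tau)+\ord_E\omega'+1=1+\delta.
$$
This is at least $1$, because $w(u)=1$ and $C$ meets the smooth locus of $W$.
\end{proof}

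For $0\neq s\in R_m$, let $N$ be the smallest integer such that $\bar s=u^Ns$ lies in $\CC[W]$. Then $N\geqslant0$, the element $\bar s$ is not divisible by $u$, and
\begin{equation}
\label{eq:vw}
v(s)=\theta m-N+w(\bar s).
\end{equation}

The next lemma is a weighted form of Pukhlikov's bound on multiplicities, and the proof adapts his cone construction (see \cite{Pukh-book}).

\begin{lemma}
\label{lemma:cone}
Let $F$ and $s$ be coprime quasi-homogeneous polynomials of degrees $d\geqslant2$ and $m$. Let $\Gamma\subset\{F=0\}$ be the cone over an irreducible projective curve, and assume that $dF\neq0$ on $\Gamma\setminus0$. Then the restriction of $s$ to $\{F=0\}$ has multiplicity at most $m$ at a general point of $\Gamma$.
\end{lemma}

\begin{proof}
Let $\mu$ be this multiplicity. Pull the curve back along the usual cover $\PP^{n+1}\to\PP(a_0,\dots,a_{n+1})$, and normalise a component. We get a smooth projective curve $T$, a base point free ample line bundle $L$, and sections $\xi_i\in H^0(L^{a_i})$ without common zeros that parametrise $\Gamma$. Let $t$ be the tautological section on the total space of $L$, and put
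$$
x_i=\xi_i+\sum_{l=1}^{a_i}o_{il}t^l
$$
for general $o_{il}\in H^0(L^{a_i-l})$. Then $F(x)=t(\Phi_1+\dots+\Phi_dt^{d-1})$. Here $\Phi_d$ is a non-zero constant, and $\Phi_1=\sum o_{i1}\partial_iF(\xi)$ is not identically zero. So $\{F(x)=0\}$ has a complete component other than the zero section. Let $Q$ be its normalisation.

At a fixed point with $t\neq0$, the vector $x$ is a surjective affine function of the parameters $o_{il}$. Since $\{F=s=0\}$ has codimension two, for general parameters only finitely many points with $t\neq0$ are mapped to it. Hence $s(x)$ is a non-zero section of $L^m$ on $Q$.

Near a zero of $t$ on $Q$, both $x$ and $\xi$ are maps to the smooth locus of $\{F=0\}$, and they agree modulo $t$. The multiplicity of $s$ is at least $\mu$ at every point of $\Gamma\setminus 0$. So $t^\mu$ divides $s(x)$. Comparing degrees on $Q$ gives $\mu\leqslant m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:points}]
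Suppose that $\dim Z\geqslant2$, and let $0\neq s\in R_m$. We must show that $v(s)\leqslant a_Em$.

If $\theta=0$, then $v$ is a divisorial valuation over $V$ with discrepancy $a_E$. By Lemma~\ref{lemma:cone}, there is $0\ne P\in Z$ with $\mult_Ps\leqslant m$. So $(V,\frac1m\Div s)$ is canonical near $P$, and we are done.

Let $\theta\neq0$. Then $f_0$ is irreducible. Indeed, suppose that it is a product of two non-constant factors. One of them vanishes on $Z$, and the other vanishes somewhere on $Z\setminus0$. This contradicts \eqref{eq:smooth}. So Lemma~\ref{lemma:cone} applies to $f_0$ and $\bar s|_{u=0}$. It gives $0\neq P\in Z$ at which $(W_0,\frac1m\Div\bar s|_{W_0})$ is log canonical. By inversion of adjunction, $(W,W_0+\frac1m\Div\bar s)$ is log canonical near $P\in C$. Thus $w(\bar s)\leqslant\delta m$, and \eqref{eq:vw} gives $v(s)\leqslant(\theta+\delta)m\leqslant a_Em$.
\end{proof}

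\section{Divisors of large discrepancy}
\label{section:large}

In this section and the next, $X$ is a double cover. We write $z=x_{n+1}$, $e=a_{n+1}$ and $f=z^2-g(x_0,\dots,x_n)$.

\begin{proposition}
\label{proposition:large}
If $a_E\geqslant1$, then $E$ is not maximal.
\end{proposition}

Suppose otherwise, and take $s_1,s_2$ as in \eqref{eq:maximal}. Put $\fa=(s_1,s_2)$, and let $\Delta=\Div s_1\cdot\Div s_2$, a cycle of codimension two on $V\setminus0$. By Theorem~\ref{theorem:points}, $Z$ is the closure of one orbit. Fix $0\neq P\in Z$.

We use two known inequalities on a smooth variety.
\begin{enumerate}[(a)]
\item If $\fa^{\lambda/m}$ is not log canonical at $P$, then $\mult_P\Delta>4m^2/\lambda^2$. For surfaces this is \cite[Theorem~3.1]{Corti} or \cite{dFEM}. The general case follows by restricting to a general surface through $P$.
\item If $\fa^{1/m}$ has a non-canonical centre of codimension at least three, then $\Delta$ has multiplicity greater than $4m^2$ along it. See \cite[Corollary~3.4]{Corti} and \cite[Chapter~2]{Pukh-book}.
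\end{enumerate}
Since $2a_E\geqslant a_E+1=A_V(v)$, inequality (a) with $\lambda=2$ gives
\begin{equation}
\label{eq:lower}
\mult_P\Delta>m^2.
\end{equation}

Consider surfaces $\Sigma\subset V$ through $P$ of the form
$$
\Sigma=V\cap\big\{x_i=\varphi_i(x_0,x_1)\text{ for }2\leqslant i\leqslant n\big\},
$$
where $\varphi_i$ is a polynomial of weighted degree at most $a_i$. We always take the $\varphi_i$ general in a family whose values at any $(x_0,x_1)\neq(x_0(P),x_1(P))$ are arbitrary. Since $V\to\A^{n+1}$ is finite, a dimension count shows that $\Sigma$ meets $\{s_1=s_2=0\}$ in a finite set. Put $i_P=\dim\mathcal{O}_{\Sigma,P}/\fa$.

\begin{lemma}
\label{lemma:Bezout}
We have $\mult_P\Sigma\cdot\mult_P\Delta\leqslant i_P\leqslant 2m^2/(a_0a_1)$.
\end{lemma}

\begin{proof}
The first inequality is \cite[Corollary~12.4]{Fulton}. The number $i_P$ is the multiplicity of an isolated solution of three equations in $x_0,x_1,z$, of weighted degrees at most $m,m,2e$. Translate the variables so that this solution has non-zero coordinates. Then replace them by their $a_0$-th, $a_1$-th and $e$-th powers. We obtain $a_0a_1e$ isolated solutions of multiplicity $i_P$, so B\'ezout's theorem gives $a_0a_1e\,i_P\leqslant2em^2$.
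\end{proof}

\begin{proof}[Proof of Proposition~\ref{proposition:large}]
Taking the $\varphi_i$ affine linear gives $\mult_P\Delta\leqslant2m^2/(a_0a_1)$. By \eqref{eq:lower}, we get $a_0=a_1=1$. By (b) and \eqref{eq:logdisc}, we get $\theta\neq0$. Hence $\alpha_0=\alpha_1=\theta$ and $x_0(P)=x_1(P)=0$. From now on we take
$$
\varphi_i=x_i(P)+\psi_i(x_0,x_1),
$$
where $\psi_i$ is a general form of degree $a_i$. By \eqref{eq:lower} and Lemma~\ref{lemma:Bezout}, the surface $\Sigma$ is smooth at $P$, and $i_P\leqslant2m^2$. There are two possibilities.
\begin{itemize}
\item $z(P)\neq0$. Then $\theta e\in\ZZ$, and $x=x_0$, $y=x_1$ are local coordinates on $\Sigma$. Put $\beta=\theta$.
\item $z(P)=0$. Since $\Sigma$ is smooth, $\partial_ig(P)\neq0$ for some $i$ with $a_i=1$. As $P\in\Lambda$, this gives $\theta(2e-1)\in\ZZ$. We take as local coordinates $y=z$ and a suitable $x\in\{x_0,x_1\}$. Put $\beta=\{\theta e\}$, which is $\theta/2$ or $(1+\theta)/2$.
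\end{itemize}
In both cases, using \eqref{eq:age}, we have
\begin{equation}
\label{eq:beta}
0<\beta\leqslant\frac{1+\theta}{2},\qquad \sum_{i=2}^n\alpha_i=1+\varepsilon-\beta.
\end{equation}

The divisors $D_i=\{x_i=\varphi_i\}$ cross normally at $P$, and $v(D_i)\geqslant\alpha_i$. Put $\lambda=(a_E+\beta-\varepsilon)/a_E$, which is positive. By \eqref{eq:maximal}, \eqref{eq:logdisc} and \eqref{eq:beta}, the pair $(V,\sum D_i,\fa^{\lambda/m})$ is not log canonical at $P$. By inversion of adjunction, neither is $(\Sigma,\fa^{\lambda/m})$. Applying (a) on $\Sigma$, we get $2m^2>4m^2/\lambda^2$, so $\lambda>\sqrt2$.

If $\varepsilon\geqslant1$, then $\lambda<1$. If $a_E\geqslant2+\theta$, then $\lambda<4/3$ by \eqref{eq:beta}. Therefore
$$
\varepsilon=0,\qquad a_E=1+\theta,\qquad\delta=1.
$$
By Lemma~\ref{lemma:degeneration}, $w$ has log discrepancy $2$, and $W$ is smooth at the generic point of $C$. So $C$ has codimension two in $W$, and $w=\mult_C$.

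Consider the threefold
$$
\overline\Sigma=W\cap\big\{\bar x_i=x_i(P)+u^{q_i}\psi_i(\bar x_0,\bar x_1)\text{ for }2\leqslant i\leqslant n\big\}.
$$
Its equations have the same linear parts at $P$ as those of $\Sigma$. So it is smooth at $P$, with local coordinates $u,\bar x,\bar y$. After extracting a root of $u$, the substitution $x_i=u^{\alpha_i}\bar x_i$ maps $(\overline\Sigma,P)$ to $(\Sigma,P)$. In coordinates, it is $(x,y)=(u^\theta\bar x,u^\beta\bar y)$.

Write each $s\in\CC[[x,y]]$ as $\sum s^{(\kappa)}$, where $s^{(\kappa)}$ is homogeneous of degree $\kappa$ for the weights $(\theta,\beta)$. If $s$ comes from $R_m$, then
$$
\bar s|_{\overline\Sigma}=\sum_\kappa u^{\kappa+N-\theta m}s^{(\kappa)}(\bar x,\bar y).
$$
Since $C$ is a divisor in $W_0$ through $P$, it contains an irreducible curve germ $\gamma\subset\overline\Sigma\cap\{u=0\}$. The multiplicity of $\bar s|_{\overline\Sigma}$ along $\gamma$ is at least $w(\bar s)$. Define a valuation on $\CC[[x,y]]$ by
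$$
\nu(s)=\min_\kappa\big(\kappa+\ord_\gamma s^{(\kappa)}\big).
$$
Then \eqref{eq:vw} gives $\nu(s_i)\geqslant v(s_i)$, so that $\nu(\fa)>(1+\theta)m$.

Recall that $i_P=\lim 2\,\mathrm{colength}(\fa^p)/p^2$. If $\gamma=\{\bar y=0\}$, then $\nu$ is the monomial valuation with weights $(\theta,1+\beta)$. Counting monomials gives
$$
i_P\geqslant\frac{\nu(\fa)^2}{\theta(1+\beta)}>\frac{2(1+\theta)^2m^2}{\theta(3+\theta)}\geqslant2m^2,
$$
which is a contradiction.

Otherwise, $\ord_\gamma s^{(\kappa)}\leqslant\deg_xs^{(\kappa)}$ whenever $s^{(\kappa)}\ne0$. Define the initial monomial of $s$ by taking first the smallest $\kappa$, and then the largest power of $x$. If it is $x^ky^l$, then $(1+\theta)k+\beta l\geqslant\nu(s)$. An ideal and its initial ideal have the same colength. So
$$
i_P\geqslant\frac{\nu(\fa)^2}{(1+\theta)\beta}>\frac{(1+\theta)m^2}{\beta}\geqslant2m^2,
$$
which is again a contradiction.
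\end{proof}

\section{Birationally rigid double covers}
\label{section:small}

Now let $a_E<1$. Then $a_E=\theta$, and Lemma~\ref{lemma:degeneration} gives $\varepsilon=\delta=0$. So $w$ is the order of vanishing along a component $C=\{u=p=0\}$ of $W_0$. Here $f_0=hp$, where $p$ is irreducible and, by \eqref{eq:smooth}, does not divide $h$. If $E$ is maximal, then two coprime homogeneous elements of $R$ have $w>0$.

The next lemma holds for any Fano hypersurface of index one. The extra generator in its proof is an unprojection variable of the kind used in \cite{CPR,ACP}.

\begin{lemma}
\label{lemma:unprojection}
Suppose that $\{p=h=f_1=0\}\subset\A^{n+2}$ is empty or has codimension three. Then every $s\in R$ with $w(s)>0$ is divisible by $p$. In particular, $E$ is not maximal.
\end{lemma}

\begin{proof}
Put $T=p(\bar x)/u$ and $S=\CC[W][T]\subset R[u^{\pm1}]$. Then $w\geqslant0$ on $S$, and
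$$
hT+f_1+uf_2+\dots=0.
$$
So $S/uS$ is a quotient of $\CC[\bar x,T]/(p,hT+f_1)$. The latter ring is a domain of dimension $n+1$, because either $h$ is constant, or $h,f_1$ is a regular sequence in the domain $\CC[\bar x]/(p)$. Since $S/uS$ also has dimension $n+1$, the two rings coincide. Thus $uS$ is prime.

The centre of $w$ on $S$ contains $u$ and dominates $C$, so it is $uS$. Hence $w$ is the $u$-adic valuation of $S$. If $w(s)>0$, then $u^{-1}s\in S$. Monomials in $u$ and the $\bar x_i$ lie in $R[u]$, while $T\in pR[u^{\pm1}]$. Taking the coefficient of $u^{-1}$, we get $s\in pR$.
\end{proof}

Write $g=g_0+g_1+\cdots$, where $g_j$ has $q$-degree $c-j$. If $c$ is odd, then $f_0=-g_0$ and $f_1=z^2-g_1$, so Lemma~\ref{lemma:unprojection} applies. If $c$ is even, then $f_0=z^2-g_0$. In this case the lemma applies unless $g_0$ is a square.

Suppose that $c$ is even and $g_0$ is a square. By \eqref{eq:smooth}, $z$ does not vanish on $(V\cap\Lambda)\setminus0$. So $\theta e\in\ZZ$, and $g_0=g|_\Lambda$ by \eqref{eq:monomial}. For the same reason, exactly one of $x_0,\dots,x_n$ is a coordinate on $\Lambda$. Call it $x$, and let $r$ be its weight. After scaling the coordinates, we have
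$$
e=kr,\qquad g_0=x^{2k},\qquad p=z-x^k,\qquad\theta=j/r
$$
for some positive integers $k$ and $j$. Denote the other $n$ variables by $y_1,\dots,y_n$ and their weights by $b_i$. We reindex so that $\theta b_i=q_i+\alpha_i$. Then $0<\alpha_i<1$, and $\varepsilon=0$ reads
\begin{equation}
\label{eq:tight}
\sum_{i=1}^n\alpha_i=1+\theta,\qquad\sum_{i=1}^nq_i=(k-1)j-1.
\end{equation}
The functions $\bar x,\bar y_i$ are algebraically independent on $C$. So $-w$ is the $q$-degree on $\CC[x,y]$, and $x$ has $q$-degree $j$.

\begin{lemma}
\label{lemma:roots}
If some $q_i$ is positive, then $w(s)\leqslant0$ for every $0\neq s\in R$.
\end{lemma}

\begin{proof}
Let $K$ be an algebraic closure of $\CC(y)$. Extend the valuation $w|_{\CC(y)}$ to $K$, and denote its negative by $\deg$. We regard $g$ as a monic separable polynomial of degree $2k$ in $K[x]$. Choose two distinct roots $\xi,\xi'$ of $g$ for which $D=\deg(\xi-\xi')$ is minimal. We first show that
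\begin{equation}
\label{eq:separation}
2D\geqslant j.
\end{equation}

Put $\sigma=\max q_i/b_i$, and assume that the maximum is attained at $i=1$. The coefficient of $x^{2k-i}$ in $g$ has $\deg\leqslant ir\sigma$. So all roots of $g$ and of $\partial_xg$ have $\deg\leqslant r\sigma<j$. The residue characteristic is zero, so the Newton polygon of $g(\xi+x)$ shows that $\partial_xg$ has a root $\eta$ with $\deg(\eta-\xi)\leqslant D$. Then
$$
\deg g(\eta)\leqslant2D+(2k-2)r\sigma.
$$

By quasi-smoothness, some power of $y_1$ is a homogeneous combination of the partial derivatives of $g$. Substitute $x=\eta$. A homogeneous polynomial of degree $m$ then has $\deg\leqslant m\sigma$, with equality for powers of $y_1$. Hence there is an index $l$ such that
$$
\deg\,(\partial g/\partial y_l)(\eta)\geqslant(2kr-b_l)\sigma.
$$
The derivation $y_l\partial/\partial y_l$ does not increase $\deg$ on $K$. Indeed, it is tangent to the toric divisor that defines $\deg$ on $\CC(y)$, and logarithmic vector fields lift to finite covers at the generic point of a divisor. Since $\partial_xg(\eta)=0$, this derivation sends $g(\eta)$ to $y_l(\partial g/\partial y_l)(\eta)$. Thus $\deg g(\eta)\geqslant q_l+(2kr-b_l)\sigma$, and
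$$
2D\geqslant2r\sigma+q_l-b_l\sigma.
$$
Put $\kappa=\sigma/\theta=q_1/(q_1+\alpha_1)$, so that $\frac12<\kappa<1$. To prove \eqref{eq:separation}, it is enough to check that
$$
(2\kappa-1)j+(1-\kappa)q_l\geqslant\kappa\alpha_l.
$$
If $q_l\geqslant1$, the left hand side is at least $\kappa$, and we are done. Let $q_l=0$. Then $\alpha_l\geqslant\theta$, and we need $j(1-\alpha_1/q_1)\geqslant\alpha_l$. Since $n\geqslant3$, there is an index $i\notin\{1,l\}$. If $\alpha_i\geqslant\theta$, then $\alpha_1+\alpha_l\leqslant1$ by \eqref{eq:tight}, which suffices. If $\alpha_i<\theta$, then $q_i\geqslant1$. Also $j\geqslant2$, because $\alpha_i\geqslant1/r$. By the choice of the index $1$, we have $\alpha_1/q_1\leqslant\alpha_i/q_i$. So
$$
\frac{\alpha_1}{q_1}\leqslant\frac{\alpha_1+\alpha_i}{2}\leqslant\frac{1+\theta-\alpha_l}{2}\leqslant\frac12,
$$
and $j(1-\alpha_1/q_1)\geqslant1$. This proves \eqref{eq:separation}.

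Now suppose that $s=A+Bz\neq0$ has $w(s)>0$, where $A,B\in\CC[x,y]$. Non-zero elements of the form $A$ or $Bz$ have $w\leqslant0$. So $w(A)=w(Bz)=-M$ for some $M\geqslant0$, and
$$
w(A^2-B^2g)=w(s)+w(A-Bz)>-M.
$$
For a real number $\rho$, define on $K[x]$
$$
\deg_\rho\sum c_i(x-\xi)^i=\max(\deg c_i+i\rho).
$$
This is additive on products and non-decreasing in $\rho$. Since $\deg\xi<j$, we have $\deg_j=-w$ on $\CC[x,y]$.

Take an irrational $\rho<D$. The dominant term of $g$ for $\deg_\rho$ is linear in $x-\xi$. So the dominant terms of $A^2$ and $B^2g$ have exponents of different parity, and cannot cancel. Also, the degree of $A$ in $x$ is at most $M/j$, so $\deg_\rho A\geqslant M-(j-\rho)M/j=\rho M/j$. Therefore
$$
\frac{2\rho M}{j}\leqslant\deg_\rho A^2\leqslant\deg_\rho(A^2-B^2g)\leqslant\deg_j(A^2-B^2g)\leqslant M-1.
$$
Letting $\rho$ tend to $D$ contradicts \eqref{eq:separation}.
\end{proof}

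\begin{proof}[Proof of Theorem~\ref{main-theorem}]
We use the Noether--Fano inequality \cite[Theorem~4.2]{Corti95} in the following form. Every Mori fibre space $Y$ carries a very ample linear system with this property: if $\chi\colon X\dashrightarrow Y$ is birational, $\mathcal{M}\subset|-mK_X|$ is the birational transform of the system, and $(X,\frac1m\mathcal{M})$ is canonical, then $\chi$ is an isomorphism. If the pair is not canonical along a divisor, then two general members of $\mathcal{M}$ show that this divisor is maximal.

Let $E$ be a maximal divisor. By Proposition~\ref{proposition:large} and Lemmas~\ref{lemma:unprojection} and~\ref{lemma:roots}, we are in the situation of \eqref{eq:tight} with all $q_i=0$. So $k=2$, $j=1$ and $b_i<r$ for all $i$. Hence $x=x_n$ and $e=2a_n$. This proves (i).

Suppose that $e=2a_n$, and put $x=x_n$ and $y=(x_0,\dots,x_{n-1})$. The weights of $y$ add up to $a_n+1$, so each is less than $a_n$. By quasi-smoothness, $g$ contains $x^4$. After removing the cubic term in $x$, the equation takes the form stated in (ii). The valuation $-\deg_x$ of $\CC(x,y)$ has two extensions $w_\pm$ to $\CC(V)$, distinguished by $w_\pm(z\mp x^2)>-2$. We have shown that a maximal divisor has $a_E=1/a_n$, and that its valuation $w$ is $w_+$ or $w_-$. These two are exchanged by $z\mapsto-z$. Put $t=z-x^2-h_2$ and $t'=z+x^2+h_2$, so that
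$$
tt'=h_3x+h_4.
$$

Let $h_3=0$. Then $w_+(t')=-2$ and $w_+(t)=2$. Since $2x^2=t'-t-2h_2$, the $\CC[y]$-module $R$ is generated by the elements $1,x$ and $t^i,xt^i,t'^i,xt'^i$ for $i\geqslant1$. The valuation $w_+$ is trivial on $\CC[y]$ and takes distinct values on these elements. So $w_+(s)>0$ implies that $t$ divides $s$. Thus there are no maximal divisors, and $X$ is birationally superrigid.

Let $h_3\neq0$. Then $h_3$ and $h_4$ are coprime. Otherwise $f$ would be a sum of two products of non-constant polynomials, and $V$ would be singular along a set of dimension at least $n-2\geqslant1$. Hence $R/tR=\CC[x,y]/(h_3x+h_4)$ is a domain. In the coordinates $x,y,t$, the equation of $X$ is
$$
2tx^2-h_3x+t^2+2th_2-h_4=0.
$$
As in \cite{CPR}, exchanging the two roots gives an involution
$$
\tau_+\colon(x,y,t)\mapsto\Big(\frac{h_3}{2t}-x,\,y,\,t\Big)
$$
of the graded ring $R[1/t]$. The valuation $\ord_t\circ\,\tau_+^*$ is trivial on $\CC(y)$, equals $-1$ on $x$, and is non-negative on $z-x^2$. So it is $w_+$. Define $\tau_-$ symmetrically.

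For a mobile system $\mathcal{M}\subset R_m$, let $\mu_\pm$ be the minimum of $w_\pm$ on $\mathcal{M}$. The birational transform of $\mathcal{M}$ under $\tau_+$ is $t^{-\mu_+}\tau_+^*\mathcal{M}$. It has degree $m-e\mu_+$, and the minimum of $w_+$ on it is $-\mu_+$. The same holds for $\tau_-$. If $(X,\frac1m\mathcal{M})$ is not canonical, then $\mu_+$ or $\mu_-$ is positive, and the corresponding involution lowers the degree. By induction on $m$, any birational map from $X$ to a Mori fibre space becomes an isomorphism after composition with a word in $\tau_+,\tau_-$. So $X$ is birationally rigid, and $\Bir(X)$ is generated by $\Aut(X)$, $\tau_+$ and $\tau_-$.

Finally, $w_+(s)+w_-(s)=-\deg_x(A^2-B^2g)\leqslant0$ for $s=A+Bz\neq0$. So we always have $\mu_++\mu_-\leqslant0$. Start with $\mathcal{M}=R_m$ for a sufficiently divisible $m$. Then $\mu_+<0$, so $\tau_+$ raises the degree. It also makes $\mu_+$ positive, and hence $\mu_-$ negative. Then $\tau_-$ raises the degree again, and so on. The same happens if we begin with $\tau_-$. Thus no non-empty alternating word in $\tau_+,\tau_-$ is biregular. This completes the proof.
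\end{proof}

\section{Evidence for Conjecture~\ref{conjecture:main}}
\label{section:evidence}

Let $X$ now be any Fano hypersurface of index one. By Theorem~\ref{theorem:points}, only points can be centres of maximal divisors. When the smallest weights are not too small, the problem reduces to a finite list of divisors.

\begin{proposition}
\label{proposition:evidence}
Suppose that $d\leqslant a_0a_1a_2$, or that $f$ contains $x_{n+1}^k$ with $k\leqslant a_0a_1$. Then every maximal divisor has discrepancy $\theta<1$. It corresponds to an irreducible factor $p$ of $f_0=hp$ for which $\{p=h=f_1=0\}$ has codimension two. In particular, $X$ has only finitely many maximal divisors.
\end{proposition}

\begin{proof}
Suppose that $E$ is maximal and $a_E\geqslant1$. Then \eqref{eq:lower} holds. In the second case, the projection $V\to\A^{n+1}$ is finite of degree $k$, and the proof of Lemma~\ref{lemma:Bezout} gives $\mult_P\Delta\leqslant km^2/(a_0a_1)$. In the first case, take instead a general affine three-dimensional subspace through $P$, with coordinates $x_0,x_1,x_2$. The same proof gives $\mult_P\Delta\leqslant dm^2/(a_0a_1a_2)$. Both bounds contradict \eqref{eq:lower}.

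Thus $a_E<1$, and we apply Lemma~\ref{lemma:unprojection}. There are finitely many possible values of $\theta$, since $\theta a_i\in\ZZ$ for some $i$.
\end{proof}

Two steps remain in a proof of Conjecture~\ref{conjecture:main}. The first is to extend Proposition~\ref{proposition:large} to hypersurfaces with small weights whose projection from the last coordinate point has large degree or is not finite. The second is to exclude or untwist the divisors to which Lemma~\ref{lemma:unprojection} does not apply. In dimension three these give the quadratic and elliptic involutions of \cite{CPR} and the invisible involutions of \cite{CP}. We have carried out both steps only for double covers.

\end{document}
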